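\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\inter}{\operatorname{int}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Finitely generated maximal subgroups]{On finitely generated maximal subgroups of symplectic groups and mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

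\begin{abstract}
We prove that for every $g \geqslant 2$ the group $\Sp_{2g}(\Z)$ has infinitely many conjugacy classes of finitely generated maximal subgroups of infinite index. These subgroups are virtually free, and their intersections with any finite-index subgroup are again maximal in it. As a consequence, the mapping class group of a surface of genus at least three has a finitely generated maximal subgroup of infinite index, and so does each of its finite-index subgroups.

The examples come from a finite cover of the modular curve, cut along a closed geodesic into a compact block and a cusped block. We deform the standard symplectic local system on the compact block and glue the two blocks back together.
\end{abstract}

\maketitle

\section{Introduction}

Maximal subgroups of arithmetic groups have attracted attention ever since Margulis and Soifer \cite{MS81} proved that a finitely generated linear group has a maximal subgroup of infinite index unless it is virtually solvable. Ivanov \cite{Iv92} obtained the analogous result for mapping class groups, and Gelander--Glasner \cite{GG08} developed a general theory of primitive actions covering both cases. In these works one constructs a proper subgroup that maps onto every finite quotient and then enlarges it by Zorn's lemma. This gives little information about the resulting maximal subgroup.

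In particular, it is a long-standing question whether a maximal subgroup of infinite index in an arithmetic lattice of higher rank can be {\em finitely generated}. The question is usually stated for $\SL_n(\Z)$; see Gelander--Meiri \cite{GM16} and the survey of Gelander--Glasner--Soifer \cite{GGS22}. The obvious candidates do not work: a subgroup that is not Zariski-dense lies in a proper congruence subgroup, and a subgroup built by ping-pong can typically be enlarged by one more generator.

We answer this question for all the groups $\Sp_{2g}(\Z)$, $g \geqslant 2$, and also its counterpart for mapping class groups of genus at least three. We know of no earlier example in the literature for either family. The groups $\SL_n(\Z)$ are not treated here.

\begin{theorem}\label{th:main}
For every $g \geqslant 2$ there is a finitely generated, virtually free subgroup $N < \Sp_{2g}(\Z)$ with the following properties.
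\begin{itemize}
\item[\textnormal{(1)}] $N$ is a maximal subgroup of infinite index. More generally, $N \cap G$ is a maximal subgroup of infinite index in $G$ for every finite-index subgroup $G \leqslant \Sp_{2g}(\Z)$.
\item[\textnormal{(2)}] If $\Delta \leqslant \Sp_{2g}(\Z)$ contains a finite-index subgroup of $N$, then either $\Delta \leqslant N$, or $\Delta$ has finite index in $\Sp_{2g}(\Z)$.
\end{itemize}
Moreover, there are infinitely many conjugacy classes of such subgroups $N$.
\end{theorem}

\noindent Since a torsion-free virtually free group is free, part (1) gives the following.

\begin{corollary}
Every torsion-free finite-index subgroup of $\Sp_{2g}(\Z)$, $g \geqslant 2$, has a maximal subgroup that is free of finite rank.
\end{corollary}

Let $\Mod(S_{g,n})$ denote the mapping class group of an orientable surface of genus $g$ with $n \geqslant 0$ punctures.

\begin{theorem}\label{th:mcg}
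If $g \geqslant 3$, then $\Mod(S_{g,n})$ and each of its finite-index subgroups has a finitely generated maximal subgroup of infinite index.
\end{theorem}

The group $N$ is the stabilizer of a set of rational points in projective space. Let $\omega$ be the standard symplectic form on $\Z^{2g}$, and put $T_z(y) = y + \omega(z,y)z$. By a {\em transvection} with {\em center} $[z] \in \PP(\Q^{2g})$ we mean a map $T_z^k$, where $z \in \Z^{2g}$ and $k \in \Z$ are non-zero. Points $[y]$ and $[z]$ are {\em orthogonal} if $\omega(y,z) = 0$.

\begin{theorem}\label{th:gluing}
Let $g \geqslant 2$. There exist a finite-index subgroup $\Gamma_0 < \SL_2(\Z)$, an injective homomorphism $\rho \colon \Gamma_0 \to \Sp_{2g}(\Z)$ with image $\Gamma$, and a $\rho$-equivariant map of $\PP^1(\Q)$ onto a set $\cC \subset \PP(\Q^{2g})$ such that:
\begin{itemize}
\item[\textnormal{(1)}] $\Gamma$ maps onto $\Sp_{2g}(\Z/n\Z)$ for every $n \geqslant 1$;
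\item[\textnormal{(2)}] each point of $\cC$ is the center of a transvection in $\Gamma$, and no two distinct points of $\cC$ are orthogonal;
\item[\textnormal{(3)}] $\Gamma$ has finite index in the stabilizer $N$ of $\cC$ in $\Sp_{2g}(\Z)$;
\item[\textnormal{(4)}] if $\delta \in \Sp_{2g}(\Z) \setminus N$, then some point of $\cC$ is orthogonal to a different point of $\delta\cC$.
\end{itemize}
\end{theorem}

Let us outline the construction. The orbifold $\HH^2/\Gamma_0$ is the union of a compact block and a cusped block along a closed geodesic. On the cusped block, $\rho$ is the standard inclusion $\SL_2(\Z) < \Sp_{2g}(\Z)$. On the compact block, we deform this inclusion without changing it on the boundary. If the boundary has a wide collar in the cusped block, then the closure of $\cC$ meets every hyperplane. Furthermore, a kind of Euclidean algorithm shows that every rational point of a certain open set is orthogonal to a point of $\cC$. Part (4) follows from these two facts.

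\begin{remark}
Several ideas in the proof have been used before. Gelander and Meiri \cite{GM16} controlled the overgroups of a subgroup of $\SL_n(\Z)$ by combining transvections with an arithmeticity criterion of Venkataramana \cite{Ven87}. Their groups are built from infinitely many generators, whereas in Theorem~\ref{th:gluing} finitely many generators handle all $\delta$ at once. Building a group from blocks with a common totally geodesic boundary is the method of Gromov and Piatetski-Shapiro \cite{GPS88}. Ping-pong with cones in symplectic groups appears in Brav--Thomas \cite{BT14}, and Section~\ref{sec:limit} is an elementary instance of the theory of Anosov representations, cf.~\cite{BPS19}. Descent arguments that identify rational points with cusps are due to Long--Reid \cite{LR02} and McMullen \cite{McM03} for Fuchsian groups, and to Filip \cite{Fil21} for thin subgroups of $\Sp_4(\Z)$.
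\end{remark}

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and lists the known results that we use. In Section~\ref{sec:gluing} we construct the two blocks and study their gluing. Theorems~\ref{th:gluing}, \ref{th:main} and \ref{th:mcg} are proved in Section~\ref{sec:proofs}. Some questions are collected in Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Symplectic lattices}
Fix $g \geqslant 2$ and write $E = \R^{2g} = V \oplus W$, where $V$ is spanned by the first pair of vectors of the standard symplectic basis and $W$ by the remaining ones. Let $V_\Z$ and $W_\Z$ be the integer lattices in $V$ and $W$, and let $w_0$ be the first basis vector of $W$. The components of $y \in E$ are denoted by $y_V$ and $y_W$, and $y^\perp \subset \PP(E)$ is the hyperplane orthogonal to $y \neq 0$. A point of $\PP(E)$ is {\em rational} if it is spanned by an integer vector, and {\em irrational} otherwise. We regard $\SL_2(\Z) = \Sp(V_\Z)$ and $\Sp(W_\Z)$ as commuting subgroups of $\Sp_{2g}(\Z)$.

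For $\xi \in V_\Z$, define $u(\xi) \in \Sp_{2g}(\Z)$ by
$$
u(\xi)y = y + \omega(w_0,y)\,\xi + \omega(\xi,y)\,w_0.
$$
These maps commute with $T_{w_0}$, and for $\gamma \in \SL_2(\Z)$ we have
\begin{equation}\label{eq:heis}
\begin{gathered}
u(\xi)u(\xi') = u(\xi+\xi')\,T_{w_0}^{\omega(\xi,\xi')}, \qquad \gamma u(\xi)\gamma^{-1} = u(\gamma\xi), \\
T_{\xi+w_0} = T_\xi T_{w_0} u(\xi).
\end{gathered}
\end{equation}
By the last identity, $\SL_2(\Z)$, $\Sp(W_\Z)$ and the maps $u(\xi)$ generate $\Sp_{2g}(\Z)$, because the group they generate contains the images of the Lickorish twists, see \cite[Chapters 4 and 6]{FM12}.

\begin{lemma}\label{lem:euclid}
If $w \in W$ spans an irrational point, then the orbit $\Sp(W_\Z)w$ contains arbitrarily short vectors $w'$ with $\omega(w_0,w') \neq 0$.
\end{lemma}
\begin{proof}
The group $\omega(W_\Z,w) \subset \R$ is not cyclic, so there is a primitive $z \in W_\Z$ for which $r = \omega(z,w)$ is non-zero and as small as we wish. Extend $z$ to a symplectic basis of $W_\Z$. To each basis vector $b$ outside the first pair, add a multiple of $z$ so that $|\omega(b,w)| \leqslant |r|$. The orthogonal complement of the new vectors is a unimodular plane containing $z$. In this plane choose $z'$ with $\omega(z,z') = 1$ and $|\omega(z',w)| \leqslant |r|$. Let $h \in \Sp(W_\Z)$ take the resulting symplectic basis to the standard one, with $hz = w_0$. All coordinates of $hw$ are at most $|r|$ in absolute value, and $\omega(w_0,hw) = r$.
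\end{proof}

\subsection{Arithmeticity and finite quotients}\label{sec:known}

\begin{theorem}[Singh--Venkataramana {\cite[Theorem 1.2]{SV14}}]\label{th:SV}
Let $\Delta \leqslant \Sp_{2g}(\Z)$ be Zariski-dense. Suppose that $\Delta$ contains three transvections whose centers span a $3$-dimensional subspace $F$ with $\omega|_F \neq 0$. If the group generated by their restrictions to $F$ contains a non-trivial element of the unipotent radical of the isometry group of $(F,\omega|_F)$, then $\Delta$ has finite index in $\Sp_{2g}(\Z)$.
\end{theorem}

\begin{corollary}\label{cor:SV}
A Zariski-dense subgroup $\Delta \leqslant \Sp_{2g}(\Z)$ containing two transvections with distinct orthogonal centers $[x]$ and $[y]$ has finite index.
\end{corollary}
\begin{proof}
By Zariski density, there is $z \in \Delta x$ such that $i = \omega(x,z)$ and $j = \omega(y,z)$ are non-zero. The span $F$ of $x,y,z$ has dimension $3$, and its radical is spanned by $r = jx - iy$. For a suitable $k \neq 0$, the element $T_x^{kj^2}T_y^{-ki^2}$ is a product of powers of the two given transvections. It fixes $x$ and $y$ and sends $z$ to $z + kijr$. Thus it is non-trivial on $F$ and trivial on $\R r$ and $F/\R r$, so Theorem~\ref{th:SV} applies.
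\end{proof}

We will also need the following classical results.
\begin{itemize}
\item For $g \geqslant 2$, every finite-index subgroup of $\Sp_{2g}(\Z)$ contains a principal congruence subgroup (Bass--Milnor--Serre \cite{BMS67}).
\item A Zariski-dense subgroup of $\SL_2(\Z)$ has open closure in $\SL_2(\widehat{\Z})$ (Matthews--Vaserstein--Weisfeiler \cite{MVW84}).
\item Every finitely generated subgroup of the virtually free group $\SL_2(\Z)$ is an intersection of finite-index subgroups (Hall \cite{Hall49}).
\end{itemize}

\subsection{Half-planes and convex bodies}\label{sec:convex}
We identify $\PP(V)$ with $\partial\HH^2$. For a closed half-plane $H \subset \HH^2$, let $\partial_\infty H$ be its closed arc at infinity. Let $Q_H$ be the quadratic form on $V$ that is $\SL_2(\R)$-equivalent to $x_1x_2$ and is positive exactly over the interior of this arc. Then $Q_{\gamma H} = Q_H \circ \gamma^{-1}$. If $H' \subset H$ and the boundary lines are at distance $d > 0$, then in suitable unimodular coordinates
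\begin{equation}\label{eq:nested}
2Q_H = x_1^2 - x_2^2, \qquad 2Q_{H'} = e^{-d}x_1^2 - e^{d}x_2^2, \qquad \text{so that} \quad Q_H \geqslant e^d Q_{H'}.
\end{equation}
In the upper half-plane model, with $[x_1:x_2]$ placed at $x_1/x_2$, a half-disc $H$ with center $t$ and radius $r$ has
\begin{equation}\label{eq:disc}
2Q_H = r x_2^2 - (x_1 - tx_2)^2/r \leqslant r x_2^2.
\end{equation}

A {\em convex body} in $\PP(E)$ is a compact convex subset of an affine chart with non-empty interior. An inclusion $K' \subset K$ of convex bodies does not increase Hilbert distances. If $K'$ lies in $\inter K$ and has Hilbert diameter at most $D$ there, then by Birkhoff's theorem \cite{Bir57} the inclusion contracts Hilbert distances by a factor less than $1$ that depends only on $D$. Hence a decreasing sequence of convex bodies shrinks to a point if infinitely many of its inclusions have this property with the same $D$.

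\subsection{Schottky subgroups of the modular group}\label{sec:schottky}
Give $V$ its standard Euclidean norm. Let $I^+, I^- \subset \PP(V)$ be disjoint closed arcs, and let $M \geqslant 1$. We call $s \in \SL_2(\Z)$ {\em $M$-expanding} for these arcs if, for both signs,
$$
[v] \notin \inter I^{\mp} \quad \Longrightarrow \quad [s^{\pm1}v] \in \inter I^{\pm} \ \text{ and } \ |s^{\pm1}v| \geqslant M|v|.
$$
Such elements exist in the residue class modulo $n$ of any $\gamma \in \SL_2(\Z)$. Indeed, choose hyperbolic elements $\gamma_1,\gamma_2 \equiv 1 \pmod n$ whose attracting and repelling points satisfy $\gamma_1^+ \in \inter I^+$, $\gamma_2^- \in \inter I^-$ and $\gamma\gamma_2^+ \neq \gamma_1^-$. Then $s = \gamma_1^j\gamma\gamma_2^j$ works for large $j$.

Let $J = \{[x_1:x_2] : |x_2| \leqslant |x_1|\}$, parametrized by the slope $x_2/x_1$. A {\em handle} is a pair $\alpha,\beta \in \SL_2(\Z)$ together with disjoint closed arcs
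$$
I_\alpha < I_{\beta^{-1}} < I_{\alpha^{-1}} < I_\beta
$$
in $\inter J$, such that each $s \in \{\alpha,\beta\}$ is $4$-expanding for $I^+ = I_s$ and $I^- = I_{s^{-1}}$.

Suppose that handles $(\alpha_i,\beta_i)$, $1 \leqslant i \leqslant k$, are placed in $J$ one after another, from left to right. They freely generate a Schottky group $A$, and we refer to the elements $\alpha_i^{\pm1},\beta_i^{\pm1}$ as {\em letters}. The points of the limit set $L$ of $A$ correspond to infinite reduced words. Let $P \subset \HH^2$ be the convex hull of $L$. Then $P/A$ is a compact surface of genus $k$ with one geodesic boundary component, represented by
$$
c = [\alpha_1,\beta_1]\cdots[\alpha_k,\beta_k], \qquad [\alpha,\beta] = \alpha\beta\alpha^{-1}\beta^{-1}.
$$
The leftmost and rightmost points of $L$ are given by the words $ccc\cdots$ and $c^{-1}c^{-1}\cdots$. They bound the component $J_0$ of $\PP(V) \setminus L$ that contains $[0:1]$. The stabilizer of $J_0$ in $A$ is $\langle c\rangle$, and every component of $\PP(V) \setminus L$ is an $A$-translate of $J_0$.

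Let $\ell$ be the axis of $c$. It bounds a half-plane $H^-$ containing $P$, and a half-plane $H^+$ with $\partial_\infty H^+ = \overline{J_0}$. Choose $e_\pm \in V$ with $ce_\pm = \mu^{\pm1}e_\pm$, where $|\mu| > 1$, such that $|\omega(e_+,e_-)| = 1$ and $[e_+ + e_-] \in J_0$. For $y \in E$ we write
$$
y = p(y)e_+ + q(y)e_- + y_W, \qquad Q(y) = p(y)q(y) = Q_{H^+}(y_V).
$$
Both $Q(y)$ and $y_W$ are unchanged by $c$. The number $\mu$ and the points $[e_\pm]$ are irrational, and $Q|_V$ is a multiple of an anisotropic integral form. Hence $|Q|$ is bounded away from zero on $V_\Z \setminus \{0\}$.

\section{The gluing construction}\label{sec:gluing}

\subsection{The compact block}\label{sec:compact}
We choose the handles from left to right, and at the same time define a homomorphism $\rho \colon A \to \Sp_{2g}(\Z)$.

\smallskip
{\em Step 1.} Take any $13$ handles. The closure of $\langle\alpha_{13},\beta_{13}\rangle$ in $\SL_2(\widehat\Z)$ contains the kernel of reduction modulo some $n$. Add handles with indices $14,\ldots,k_0$ whose elements $\alpha_i$ represent all of $\SL_2(\Z/n\Z)$. For $13 \leqslant i \leqslant k_0$, put $\rho(\alpha_i) = \alpha_i$ and $\rho(\beta_i) = \beta_i$. These elements generate a dense subgroup of $\SL_2(\widehat\Z)$.

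\smallskip
{\em Step 2.} For $i \leqslant 12$, consider the equation
$$
(1 - \alpha_i\beta_i\alpha_i^{-1})\,\xi_i + \alpha_i(1 - \beta_i\alpha_i^{-1}\beta_i^{-1})\,\xi_i' = 0.
$$
The coefficient of $\xi_i'$ is invertible over $\Q$, because $\alpha_i$ is hyperbolic. So there is a solution in which $\xi_i$ is a non-zero multiple of $(0,1)$ and the four coordinates of $\xi_i,\xi_i'$ are integers with greatest common divisor $1$. By \eqref{eq:heis}, the equation implies that
$$
[u(\xi_i)\alpha_i,\ u(\xi_i')\beta_i] = [\alpha_i,\beta_i]\,T_{w_0}^{m_i}
$$
for some $m_i \in \Z$. By the pigeonhole principle, there is a non-empty set $\Sigma \subset \{1,\ldots,12\}$ such that $m = \sum_{i\in\Sigma} m_i$ is divisible by $12$. Put
$$
\rho(\alpha_i) = u(\xi_i)\alpha_i, \qquad \rho(\beta_i) = u(\xi_i')\beta_i \qquad (i \in \Sigma).
$$
For the remaining $i \leqslant 12$, put $\rho(\alpha_i) = \alpha_i$ and $\rho(\beta_i) = \beta_i$.

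\smallskip
{\em Step 3.} The element $T_{w_0}$ lies in a copy of $\SL_2(\Z)$ inside $\Sp(W_\Z)$, and the abelianization of $\SL_2(\Z)$ has order $12$. Hence we can write
$$
T_{w_0}^{-m} = \prod_{i=k_0+1}^{k} [h_i,h_i'], \qquad h_i,h_i' \in \Sp(W_\Z).
$$
By appending pairs with $h_i' = 1$, we may assume that the $h_i$ generate $\Sp(W_\Z)$. Choose the arcs for the handles $k_0+1,\ldots,k$. Their elements $\alpha_i,\beta_i$ will be specified in Step 4, and we put $\rho(\alpha_i) = \alpha_ih_i$ and $\rho(\beta_i) = \beta_ih_i'$. Whatever these elements are, we have
\begin{equation}\label{eq:boundary}
\rho(c) = c.
\end{equation}

\smallskip
{\em Step 4.} Fix $0 < \theta \leqslant 1$ such that $\theta^2$ is smaller than the distance, in slope, between any two of the arcs $I_s$. For $\tau > 0$, modify the standard basis of $E$ by dividing $w_0$ by $\tau$ and multiplying its symplectic partner by $\tau$. Give $E$ the Euclidean norm for which this basis is orthonormal. Then $|\omega(y,y')| \leqslant |y||y'|$ and $\|u(\xi) - 1\| \leqslant 2\tau|\xi|$. Let $\lambda(y)$ be the first coordinate of $y_V$, and for each letter $s$ put
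$$
U_s = \{y \in E : y_V \neq 0,\ [y_V] \in I_s,\ |y_W| \leqslant \theta|\lambda(y)|\}.
$$
This set consists of two opposite convex {\em half-cones}, distinguished by the sign of $\lambda$, and it projects to a convex body in $\PP(E)$. On $U_s$ we have $|y| \leqslant 2|\lambda(y)|$. By the choice of $\theta$,
\begin{equation}\label{eq:sign}
\omega(y,y')\,\omega(y_V,y'_V) > 0 \qquad (y \in U_s,\ y' \in U_t,\ s \neq t).
\end{equation}
We now arrange that, for all letters $s$ and $t \neq s^{-1}$,
\begin{equation}\label{eq:pingpong}
\rho(s)y \in \inter U_s \quad \text{and} \quad \lambda(\rho(s)y)\,\lambda(sy_V) > 0 \qquad (y \in U_t).
\end{equation}
If $s$ is $M$-expanding, then $|\lambda(sy_V)| \geqslant M|\lambda(y)|/2$ on $U_t$. Thus \eqref{eq:pingpong} holds whenever $\rho(s) = sh$ with $h \in \Sp(W_\Z)$ and $M \geqslant 4\|h\|$. In particular, it holds if $\rho(s) = s$. In orthonormal coordinates the sets $U_s$ do not depend on $\tau$, and $\rho(s) \to s$ as $\tau \to 0$ for the letters with index in $\Sigma$. Since \eqref{eq:pingpong} is an open condition, it holds for these letters when $\tau$ is small. Fix such a $\tau$. Finally, for $i > k_0$, choose $\alpha_i$ and $\beta_i$ to be $M$-expanding with $M \geqslant 4\max(\|h_i^{\pm1}\|,\|{h_i'}^{\pm1}\|)$.

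The group $A$, the homomorphism $\rho$ and the norm are fixed from now on.

\subsection{The limit map of the compact block}\label{sec:limit}
Let $\widehat L = \{v \in V \setminus \{0\} : [v] \in L\}$.

\begin{lemma}\label{lem:limit}
There is a continuous map $\varphi \colon \widehat L \to E \setminus \{0\}$, with $\varphi(rv) = r\varphi(v)$ for all real $r \neq 0$, such that:
\begin{itemize}
\item[\textnormal{(1)}] $\rho(a)\varphi(v)$ is a positive multiple of $\varphi(av)$ for all $a \in A$, and $\varphi(e_\pm) = e_\pm$;
\item[\textnormal{(2)}] $\omega(\varphi(v),\varphi(v'))\,\omega(v,v') > 0$ whenever $[v] \neq [v']$;
\item[\textnormal{(3)}] all the points $[\varphi(v)]$ are irrational.
\end{itemize}
Moreover, there is a constant $C_0$ such that for all $a \in A$ and $w \in W$,
\begin{equation}\label{eq:W}
|\rho(a)w|^2 \leqslant C_0\,|\rho(a)e_+|\,|\rho(a)e_-|\,|w|^2.
\end{equation}
\end{lemma}
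\begin{proof}
Let $[v]$ correspond to the reduced word $s_1s_2\cdots$, and put $a_n = s_1\cdots s_n$. By \eqref{eq:pingpong} and Section~\ref{sec:convex}, the cones $\rho(a_n)U_{s_{n+1}}$ shrink to a line. Let $\varphi(v)$ be the vector on this line with $\lambda(\varphi(v)) = \lambda(v)$. The map $\varphi$ is continuous and projectively equivariant, and $v$ and $\varphi(v)$ lie in the same half-cone of $U_{s_1}$.

If $s \neq s_1^{-1}$, then $\lambda \circ s$ has constant sign on this half-cone, so \eqref{eq:pingpong} shows that $\rho(s)\varphi(v)$ is a positive multiple of $\varphi(sv)$. The case $s = s_1^{-1}$ follows by applying this to $s^{-1}$ and $sv$. By \eqref{eq:boundary}, the vector $e_\pm$ lies in all the cones defining $\varphi(e_\pm)$. This proves (1). To prove (2), we use (1) to reduce to the case where the words of $[v]$ and $[v']$ begin with different letters, and apply \eqref{eq:sign}.

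Next, there is a constant $C_1$ such that
\begin{equation}\label{eq:growth}
\|\rho(a)\|\,|y| \leqslant C_1|\rho(a)y|
\end{equation}
whenever $y = \varphi(v)$ with $[v] \in I_t$ and the word $at$ is reduced. Indeed, by compactness there is $r > 0$, independent of $v$, such that $y \pm z$ lie in one half-cone of $U_t$ for all $z$ with $|z| \leqslant r|y|$. Their images under $\rho(a)$ lie in one half-cone of some $U_s$. Therefore
$$
|\rho(a)z| \leqslant |\lambda(\rho(a)(y+z))| + |\lambda(\rho(a)(y-z))| = 2|\lambda(\rho(a)y)| \leqslant 2|\rho(a)y|,
$$
which gives \eqref{eq:growth}.

Suppose that $\varphi(v)$ is an integer vector. Applying \eqref{eq:growth} to $a_n$ and the non-zero integer vector $\rho(a_n)^{-1}\varphi(v)$, we see that the integer matrices $\rho(a_n)$ are bounded. They then take finitely many values, which is impossible because the cones $\rho(a_n)U_{s_{n+1}}$ shrink to a line. This proves (3).

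Both sides of \eqref{eq:W} are unchanged when $a$ is replaced by $ac$, so we may assume that $a$ is a shortest word in $a\langle c\rangle$. Then fewer than $4k$ letters of $a$ cancel against the infinite word of $[e_+]$. Write $a = a'a''$, where $a''$ is the cancelled part, and apply \eqref{eq:growth} to $a'$ and $\rho(a'')e_+$. As there are finitely many possibilities for $a''$, the ratio $\|\rho(a)\|/|\rho(a)e_+|$ is bounded. The same holds for $e_-$, and \eqref{eq:W} follows.
\end{proof}

\subsection{Crossing the compact block}
The next two lemmas describe the effect of $\rho(A)$ on vectors close to $V$ and on vectors close to $e_+^\perp$, respectively.

\begin{lemma}\label{lem:cross}
There are constants $0 < \varepsilon \leqslant 1$ and $C > 0$ such that the $c$-invariant cones
$$
K^+ = \{y : |y_W|^2 \leqslant \varepsilon Q(y)\}, \qquad K^- = \{y : |y_W|^2 \leqslant -CQ(y)\}
$$
have the following property. If $a \in A \setminus \langle c\rangle$ and $y \in K^+$, then $\rho(a)y \in K^-$ and $Q(y) \leqslant -CQ(\rho(a)y)$.
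\end{lemma}
\begin{proof}
The distance between $\ell$ and $a\ell$ is bounded below by a positive constant, so the projection of $a\ell$ to $\ell$ has bounded length. After multiplying $a$ on the left by a power of $c$, we may therefore assume that $[ae_\pm]$ lie in a fixed compact subset of $L \setminus \{[e_+],[e_-]\}$.

The segment from $ae_+$ to $ae_-$ projects onto $a\overline{J_0}$, which is disjoint from $\overline{J_0}$. So the coordinates $p$ and $q$ have constant and opposite signs on it. Put $f_\pm = \rho(a)e_\pm$. Up to sign, $p$ and $q$ are the pairings with $e_-$ and $e_+$. By Lemma~\ref{lem:limit}, they have the same signs at $f_\pm$ as at $ae_\pm$. By compactness, there is $\kappa_0 > 0$, independent of $a$, with $|p(f_\pm)|, |q(f_\pm)| \geqslant \kappa_0|f_\pm|$.

Let $y = r_+e_+ + r_-e_- + w \in K^+$. We may assume that $r_\pm \geqslant 0$. Put $\nu = r_+|f_+| + r_-|f_-|$. Since $|f_+||f_-| \geqslant |\omega(f_+,f_-)| = 1$, we have
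$$
\nu^2 \geqslant 4Q(y)|f_+||f_-| \geqslant 4Q(y).
$$
Together with \eqref{eq:W}, the first inequality gives $|\rho(a)w|^2 \leqslant C_0\varepsilon\nu^2/4$.

The vector $r_+f_+ + r_-f_-$ has norm at most $\nu$. Its coordinates $p$ and $q$ have opposite signs and absolute values at least $\kappa_0\nu$. Hence, if $\varepsilon$ is small enough (independently of $a$), then
$$
|\rho(a)y| \leqslant 2\nu, \qquad -Q(\rho(a)y) \geqslant \kappa_0^2\nu^2/4.
$$
The lemma follows with $C = 16/\kappa_0^2$.
\end{proof}

Consider the compact set
$$
Y = \{te_+ + w : 1 \leqslant |t| \leqslant |\mu|,\ w \in W,\ |w| = 1\}.
$$

\begin{lemma}\label{lem:steer}
There are constants $\kappa, M_0 > 0$ with the following property. For every $y$ within distance $\kappa$ of $Y$ there exist $a,a' \in A$ such that, for all $v \in V$ with $|v| \leqslant \kappa$, the vectors
$$
y' = \rho(a)y, \qquad y'' = \rho(a')(v + y'_W)
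$$
satisfy
$$
0 < Q(y') \leqslant M_0, \qquad y'_W \neq 0, \qquad 0 < Q(y'') \leqslant M_0, \qquad \kappa \leqslant |y''_W| < 1.
$$
\end{lemma}
\begin{proof}
By continuity and the compactness of $Y$, it suffices to treat $y = te_+ + w \in Y$ and $v = 0$, and to find $a,a'$ with $Q(y') > 0$, $Q(y'') > 0$ and $0 < |y''_W| < 1$.

Fix $i \in \Sigma$ and write $\alpha = \alpha_i$, $\xi = \xi_i$. Since $[\xi] = [0:1] \in J_0$, we have $Q(\xi) > 0$. By Step 3, for every $h \in \Sp(W_\Z)$ there is $a_h \in A$ with $\rho(a_h) = a_hh$. For any $z \in E$, the $V$- and $W$-components of $\rho(\alpha a_h)z$ are
\begin{equation}\label{eq:move}
\alpha a_hz_V + \omega(w_0,hz_W)\,\xi \qquad \text{and} \qquad hz_W + \omega(\xi,\alpha a_hz_V)\,w_0.
\end{equation}

Choose $h$ with $r = \omega(w_0,hw) \neq 0$, and put $y_n = \rho(\alpha a_hc^{-n})y$. By \eqref{eq:move}, the $V$-component of $y_n$ tends to $r\xi$, so $Q(y_n) > 0$ for large $n$. Its $W$-component is
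$$
z_n = hw + t\mu^{-n}\omega(\xi,\alpha a_he_+)\,w_0.
$$
The coefficient of $w_0$ here is non-zero, because $[\xi]$ is rational and $[e_+]$ is not. Since $\omega(w_0,z_n) = r$, the point $[z_n]$ is rational only if $z_n/r$ is a rational vector. This cannot happen for three consecutive values of $n$, since $z_n - z_{n+1} = \mu(z_{n+1} - z_{n+2}) \neq 0$ and $\mu \notin \Q$. So we can take $a = \alpha a_hc^{-n}$ such that $Q(y') > 0$ and $[y'_W]$ is irrational.

By Lemma~\ref{lem:euclid}, there is $h' \in \Sp(W_\Z)$ with $|h'y'_W| < 1$ and $\omega(w_0,h'y'_W) \neq 0$. Take $a' = \alpha a_{h'}$. Then \eqref{eq:move} gives $y'' = \omega(w_0,h'y'_W)\,\xi + h'y'_W$, as required.
\end{proof}

\subsection{The cusped block and the gluing}\label{sec:cusped}
Balancing the coordinates $p$ and $q$ by a power of $c$, we find a constant $C_2$ such that every $v \in V$ with $Q(v) \neq 0$ satisfies $|c^nv|^2 \leqslant C_2|Q(v)|$ for some $n \in \Z$. Put $\eta = \kappa/|e_-|$, and let $R > 0$ be any number so large that
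\begin{equation}\label{eq:R}
e^{-2R} + \frac{C}{\varepsilon}\,e^{-R} \leqslant \frac14, \qquad C_2M_0e^{-R} \leqslant \kappa^2, \qquad M_0e^{-R} < \eta\kappa^2.
\end{equation}

Since $P/A$ is compact, the elements $\gamma \in \SL_2(\Z)$ with $d(P,\gamma P) \leqslant R$ form finitely many double cosets of $A$. By Hall's theorem, there is a finite-index subgroup $\Gamma_0 < \SL_2(\Z)$ containing $A$ such that
$$
d(P,\gamma P) > R \qquad \text{for all } \gamma \in \Gamma_0 \setminus A.
$$
In particular, $-1 \notin \Gamma_0$.

The lines $\gamma\ell$, $\gamma \in \Gamma_0$, will be called {\em walls}. They are disjoint and locally finite, and cut $\HH^2$ into closed {\em regions}. One of the two regions adjacent to $\ell$ is $P$. Let $X$ be the other one, and let $B$ be its stabilizer in $\Gamma_0$. The group $\Gamma_0$ acts on the dual tree of the walls without inversions and transitively on edges. Hence
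$$
\Gamma_0 = A *_{\langle c\rangle} B.
$$
By \eqref{eq:boundary}, we can extend $\rho$ to $\Gamma_0$ by putting $\rho(b) = b$ for all $b \in B$. Let $\Gamma = \rho(\Gamma_0)$.

The half-planes cut off by the walls of $X$ are the $bH^-$, $b \in B$. For $b \notin \langle c\rangle$ we have $bH^- \subset H^+$ and $d(\ell,b\ell) > R$. To every half-plane $H = \gamma H^\pm$ bounded by a wall, where $\gamma \in \Gamma_0$, we attach
$$
K(H) = \PP(\rho(\gamma)K^\pm), \qquad F_H = \pm\,Q \circ \rho(\gamma)^{-1}.
$$
These do not depend on the choice of $\gamma$. The set $K(H)$ is a solid ellipsoid containing the projective segment $\rho(\gamma)\partial_\infty H^\pm$, and $F_H \geqslant 0$ over $K(H)$.

\begin{lemma}\label{lem:nest}
If $H' \subset H$ are half-planes bounded by walls, then $K(H') \subset K(H)$. For every strictly decreasing sequence $(H_n)$ of such half-planes, $\bigcap_n K(H_n)$ is a single irrational point.
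\end{lemma}
\begin{proof}
It suffices to consider consecutive half-planes $H' \subsetneq H$. Up to the action of $\Gamma_0$, there are two cases.

Suppose that $H = H^-$ and $H' = aH^+$ with $a \in A \setminus \langle c\rangle$. Then Lemma~\ref{lem:cross} gives $K(H') \subset K(H)$ and $F_{H'} \leqslant CF_H$ over $K(H')$.

Suppose that $H = H^+$ and $H' = bH^-$ with $b \in B \setminus \langle c\rangle$. Then $F_H(y) = Q_H(y_V)$ and $F_{H'}(y) = Q_{H'}(y_V)$. In the coordinates \eqref{eq:nested} and the chart $x_1 = 1$, the body $K(H)$ is the ball $x_2^2 + 2|y_W|^2/\varepsilon \leqslant 1$. On $K(H')$ we have $x_2^2 \leqslant e^{-2R}$ and $2|y_W|^2 \leqslant Ce^{-R}$. By \eqref{eq:R}, the body $K(H')$ lies in the concentric ball of radius $1/2$. Moreover, $F_{H'} \leqslant e^{-R}F_H$ over $K(H')$.

In a sequence of consecutive half-planes the two cases alternate. By Section~\ref{sec:convex}, the bodies $K(H_n)$ shrink to a point $[z]$. Since $Ce^{-R} \leqslant 1/4$, we have $F_{H_n}(z) \to 0$. On the other hand, a non-zero vector of $K^\pm$ has non-zero $V$-component. If $z$ were an integer vector, then each $F_{H_n}(z)$ would be a value of $|Q|$ on $V_\Z \setminus \{0\}$. These values are bounded away from zero, so $[z]$ is irrational.
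\end{proof}

\subsection{The cusp set}
The image of $P$ in $\HH^2/\SL_2(\Z)$ is compact. Hence every rational point $r \in \PP(V)$ is the base of a horoball disjoint from all $\SL_2(\Z)$-translates of $P$. This horoball lies in a unique region $\gamma X$, $\gamma \in \Gamma_0$, and we call $r$ a {\em cusp} of that region. The cusps of $X$ are exactly the rational points of its ideal boundary $\partial_\infty X$. Any other rational point lies in the interior of $\partial_\infty(bH^-)$ for some $b \in B$.

For a cusp $r$ of $X$ and $\gamma \in \Gamma_0$, put $\psi(\gamma r) = \rho(\gamma)r \in \PP(E)$. This is well defined because $\rho$ is the inclusion on $B$. We obtain a $\rho$-equivariant map $\psi$ on $\PP^1(\Q)$, and we set
$$
\cC = \psi(\PP^1(\Q)), \qquad \Lambda = \overline{\cC} \subset \PP(E).
$$
The set $\cC$ consists of finitely many $\Gamma$-orbits. If $[x]$ is a cusp of $X$, then $\Gamma_0$ contains a transvection with center $[x]$, and this transvection preserves $X$. Thus every point of $\cC$ is the center of a transvection in $\Gamma$. Powers of these transvections move $[e_+]$ towards the cusps of $X$, and powers of $c$ move a cusp of $X$ towards $[e_\pm]$. Therefore
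\begin{equation}\label{eq:Lambda}
[e_\pm] \in \Lambda = \overline{\Gamma[e_+]}.
\end{equation}

\begin{lemma}\label{lem:cusp}
Let $[x]$ be a cusp of $X$. There is a constant $C_x$ such that, if $[y] = \psi(r)$ with $r \neq [x]$, then
$$
\omega(x,y) \neq 0 \qquad \text{and} \qquad |y_W| \leqslant C_x|\omega(x,y)|.
$$
Moreover, $x^\perp \cap \Lambda = \{[x]\}$.
\end{lemma}
\begin{proof}
If $r$ is a cusp of $X$, then $y \in V$ and the first assertion is clear. Otherwise $r$ is a cusp of a region $X'$ contained in $H = bH^-$ for some $b \in B$. There is a half-plane $H'$, bounded by a wall of $X'$, with $X' \subset H' \subset H$. By the definitions $[y] \in K(H')$, so $[y] \in K(H)$ by Lemma~\ref{lem:nest}. That is, $|y_W|^2 \leqslant CQ_H(y_V)$. In particular, $y_V \neq 0$ and $[y_V] \in \partial_\infty H$. This arc does not contain $[x]$, so $\omega(x,y) = \omega(x,y_V) \neq 0$.

Place $[x]$ at infinity in the upper half-plane model. The walls avoid a horoball at $[x]$, so the half-discs $bH^-$ have bounded radii. The inequality now follows from \eqref{eq:disc}. It holds for $y = x$ as well, and so extends by continuity to all $[y] \in \Lambda$. If such a point is orthogonal to $[x]$, then $y_W = 0$, and hence $[y] = [x]$.
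\end{proof}

The next two lemmas are the two facts mentioned in the introduction.

\begin{lemma}\label{lem:block}
Every hyperplane $y^\perp \subset \PP(E)$ contains a point of $\Lambda$ that either is irrational or belongs to $\cC$.
\end{lemma}
\begin{proof}
Let $Z$ be the union of the $\Gamma$-translates of $\partial_\infty X \subset \PP(V)$ and of $\PP(\varphi(\widehat L))$. The endpoints of walls are dense in $\PP(V)$, so $\partial_\infty X$ contains no arc. It is therefore the closure of the set of endpoints $b[e_\pm]$, $b \in B$, of its complementary arcs. Also, $\PP(\varphi(\widehat L))$ is the closure of $\rho(A)[e_+]$. Thus $Z \subset \Lambda$ by \eqref{eq:Lambda}. By Lemma~\ref{lem:limit}(3), every rational point of $Z$ belongs to $\cC$. So we may assume that $y^\perp \cap Z = \emptyset$.

For $\gamma \in \Gamma_0$, the hyperplane $y^\perp$ then meets the projective line $\rho(\gamma)\PP(V)$ in a single point, different from $\rho(\gamma)[e_\pm]$. This point lies in exactly one of the two segments $\rho(\gamma)\partial_\infty H^\pm$, and we call the corresponding half-plane $\gamma H^\pm$ {\em marked}. Thus each wall has exactly one marked side.

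We claim that every region has a wall whose marked side faces away from that region. After translating $y$, we may assume that the region is $X$ or $P$. For $X$, the point $y^\perp \cap \PP(V)$ is not in $\partial_\infty X$. It therefore lies in some $\partial_\infty(bH^-)$, and $bH^-$ is marked.

For $P$, suppose that no half-plane $aH^+$, $a \in A$, is marked. Then $\omega(y,\rho(a)e_+)$ and $\omega(y,\rho(a)e_-)$ have the same sign for every $a \in A$. Consider the function
$$
f(v) = \operatorname{sign}\omega(y,\varphi(v)), \qquad v \in \widehat L.
$$
It is odd, locally constant and takes the values $\pm1$. By Lemma~\ref{lem:limit}(1), we have $f(ae_+) = f(ae_-)$. Every component of $V \setminus (\widehat L \cup \{0\})$ is a sector bounded by the rays through $ae_+$ and $ae_-$, or by their negatives. Extend $f$ to each sector by its common value on the two sides. The result is an odd locally constant function $V \setminus \{0\} \to \{\pm1\}$, which is impossible. This proves the cla.

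Start in $X$ and repeatedly cross a wall into its marked side. We never cross back, so we obtain a strictly decreasing sequence of marked half-planes $H_n$. Each $K(H_n)$ meets both $y^\perp$ and $\Lambda$. By Lemma~\ref{lem:nest}, these bodies shrink to an irrational point of $y^\perp \cap \Lambda$.
\end{proof}

Consider the open set
$$
\Omega = \{[y] \in \PP(E) : |Q(y)| < \eta|y_W|^2\}.
$$

\begin{lemma}\label{lem:descent}
Every rational point of $\Omega$ is orthogonal to a point of $\cC$ different from itself.
\end{lemma}
\begin{proof}
Call a non-zero integer vector $y$ {\em bad} if $[y]$ is orthogonal to no point of $\cC \setminus \{[y]\}$. The set of bad vectors is $\Gamma$-invariant. We first make the following observation.

\smallskip
$(*)$ {\em If $z$ is bad, $z_W \neq 0$ and $Q(z) > 0$, then there is a bad vector $v + z_W$, with $v \in V$, such that $|Q(v)| \leqslant e^{-R}Q(z)$ and $|v|^2 \leqslant C_2e^{-R}Q(z)$.}

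\smallskip
Indeed, $[z]$ is orthogonal to $[z_V]$ and different from it, so the rational point $[z_V]$ is not a cusp of $X$. It therefore lies in the interior of $\partial_\infty(bH^-)$ for some $b \in B$. As $Q(z) > 0$, we have $b \notin \langle c\rangle$. By \eqref{eq:nested},
$$
0 < -Q(b^{-1}z_V) \leqslant e^{-R}Q(z).
$$
Now take the vector $c^nb^{-1}z$, with $n$ as in the definition of $C_2$. This proves $(*)$.

Suppose that there is a bad vector $y$ with $[y] \in \Omega$. Choose one for which $\nu = |y_W| > 0$ is minimal. We have $y_V \neq 0$, since otherwise $y$ would be orthogonal to all cusps of $X$. Hence $p(y) \neq 0$, and after applying a power of $c$ we may assume that $\nu \leqslant |p(y)| \leqslant |\mu|\nu$. Then $|q(y)| < \eta\nu$, so $y/\nu$ lies within distance $\kappa$ of $Y$.

Let $a,a'$ be given by Lemma~\ref{lem:steer} for $y/\nu$. The vector $y' = \rho(a)y$ is bad, with $y'_W \neq 0$ and $0 < Q(y') \leqslant M_0\nu^2$. By $(*)$ and \eqref{eq:R}, there is a bad vector $v + y'_W$ with $|v| \leqslant \kappa\nu$. Its image $y''$ under $\rho(a')$ is bad and satisfies
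$$
0 < Q(y'') \leqslant M_0\nu^2, \qquad \kappa\nu \leqslant |y''_W| < \nu.
$$
Applying $(*)$ again, we obtain a bad vector $z$ with $z_W = y''_W$ and
$$
|Q(z)| \leqslant M_0e^{-R}\nu^2 < \eta\kappa^2\nu^2 \leqslant \eta|z_W|^2.
$$
Thus $[z] \in \Omega$ and $|z_W| < \nu$, contradicting the minimality of $\nu$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:gluing}}
We use the objects $\Gamma_0$, $\rho$, $\psi$ and $\cC$ of Section~\ref{sec:gluing}. By Lemma~\ref{lem:cusp} and equivariance, $\psi$ sends distinct points to non-orthogonal points. In particular, $\psi$ is injective. The kernel of $\rho$ therefore acts trivially on $\PP^1(\Q)$. Since $-1 \notin \Gamma_0$, this kernel is trivial.

\medskip
(1). Let $\overline\Gamma$ be the closure of $\Gamma$ in the congruence topology of $\Sp_{2g}(\Z)$. It contains $\SL_2(\Z)$ by Step 1, and then $\Sp(W_\Z)$ by Step 3. By \eqref{eq:heis}, the vectors $\xi$ with $u(\xi) \in \overline\Gamma$ form an $\SL_2(\Z)$-invariant subgroup of $V_\Z$, which must be $dV_\Z$ for some $d \geqslant 0$. By Step 2, it contains $\xi_i$ and $\xi_i'$ for $i \in \Sigma$, so $d = 1$. Hence $\overline\Gamma = \Sp_{2g}(\Z)$. This proves (1), and shows also that $\Gamma$ is Zariski-dense. Consequently, $\cC$ spans $E$.

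\medskip
(2). Both assertions have already been established.

\medskip
(3). Let $[x]$ be a cusp of $X$, with $x$ primitive, and let $N_x$ be its stabilizer in $N$. Take an integer vector $y$ with $[y] \in \cC$. For $\delta \in N_x$ we have $|\omega(x,\delta y)| = |\omega(x,y)|$. By Lemma~\ref{lem:cusp}, the images of the integer vectors $\delta y$ in $E/\R x$ are bounded, so there are finitely many of them. Since $\cC$ spans $E$, the image of $N_x$ in $\mathrm{GL}(E/\R x)$ is finite.

An element of $\Sp_{2g}(\Z)$ acting trivially on $E/\R x$ is a power of $T_x$, and $\Gamma$ contains a non-trivial power of $T_x$. Thus $\Gamma \cap N_x$ has finite index in $N_x$. By equivariance, the same holds at every point of $\cC$. The orbit $N[x]$ is a finite union of $\Gamma$-orbits, with representatives $[x_j]$, and so
$$
[N:\Gamma] = \sum_j\, [N_{x_j} : \Gamma \cap N_{x_j}] < \infty.
$$

\medskip
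(4). Let $\delta \in \Sp_{2g}(\Z)$, and suppose that no point of $\cC$ is orthogonal to a different point of $\delta\cC$. The same then holds for $\delta^{-1}$. We must show that $\delta \in N$.

Let $\gamma \in \Gamma$. By Lemma~\ref{lem:descent}, the set $\gamma^{-1}\delta\cC$ is disjoint from the open set $\Omega$, and hence so is its closure $\gamma^{-1}\delta\Lambda$. By Lemma~\ref{lem:block}, this closure meets the hyperplane $e_+^\perp = \PP(\R e_+ \oplus W)$. The form $Q$ vanishes on $\R e_+ \oplus W$, so every point of $e_+^\perp$ other than $[e_+]$ lies in $\Omega$. It follows that $\gamma[e_+] \in \delta\Lambda$ for every $\gamma \in \Gamma$. By \eqref{eq:Lambda}, we get $\Lambda \subset \delta\Lambda$. Applying this also to $\delta^{-1}$ gives $\delta\Lambda = \Lambda$.

Now let $[x] \in \cC$. By Lemma~\ref{lem:cusp} and equivariance, $x^\perp \cap \Lambda = \{[x]\}$. Therefore $(\delta x)^\perp \cap \Lambda$ consists of the single point $[\delta x]$. This point is rational, so it belongs to $\cC$ by Lemma~\ref{lem:block}. Thus $\delta\cC \subset \cC$, and likewise $\delta^{-1}\cC \subset \cC$. Hence $\delta \in N$. \qed

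\subsection{Proof of Theorem~\ref{th:main}}
Let $\Gamma$, $\cC$ and $N$ be as above. The group $N$ contains $\Gamma \cong \Gamma_0$ with finite index, so it is finitely generated and virtually free. It has infinite index in $\Sp_{2g}(\Z)$, because the latter contains $\Z^2$. We begin with the second assertion.

\medskip
(2). The group $\Delta$ contains a finite-index subgroup of $\Gamma$. Hence it is Zariski-dense, and every point of $\cC$ is the center of a transvection in $\Delta$. If $\delta \in \Delta \setminus N$, then the same is true of every point of $\delta\cC$. By Theorem~\ref{th:gluing}(4), the group $\Delta$ then contains two transvections with distinct orthogonal centers. It has finite index by Corollary~\ref{cor:SV}.

\medskip
(1). Suppose that $N \cap G \leqslant \Delta \leqslant G$ and $\Delta \neq N \cap G$. By part (2), $\Delta$ has finite index, so it contains a principal congruence subgroup $G_0$. Theorem~\ref{th:gluing}(1) gives $\Gamma G_0 = \Sp_{2g}(\Z)$. As $G_0 \leqslant G$, we obtain $G = (\Gamma \cap G)G_0 \leqslant \Delta$. Thus $N \cap G$ is maximal in $G$.

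\medskip
It remains to distinguish infinitely many conjugacy classes, which we do by letting $R \to \infty$. First, $N$ determines $\cC$. Indeed, the center of any transvection in $N$ is a limit of points of $\cC$, so $\Lambda$ is the closure of the set of these centers. By Lemmas~\ref{lem:cusp} and \ref{lem:block}, $\cC$ is the set of rational points $[z]$ with $z^\perp \cap \Lambda = \{[z]\}$.

Let $n(\cC)$ be the supremum of the integers $n \geqslant 0$ for which there exist $x,y \in \Z^{2g}$ with $\omega(x,y) = 1$ and
$$
[ix + jy] \in \cC \qquad \text{for all } i,j \in \Z \text{ with } 0 < \max(|i|,|j|) \leqslant n.
$$
This is an invariant of the conjugacy class of $N$, and it is finite. To see this, note that by Lemma~\ref{lem:cusp} the pairs with $\omega(x,y) = 1$ and $[x],[y] \in \cC$ form finitely many $\Gamma$-orbits. If $n(\cC)$ were infinite, then $\cC$ would contain all rational points of some rational projective line. A point of $\cC$ outside that line would be orthogonal to one of them, contrary to Theorem~\ref{th:gluing}(2).

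On the other hand, given $n$, we can move the finitely many points $[i:j]$ with $0 < \max(|i|,|j|) \leqslant n$ into $J_0$ by one element of $\SL_2(\Z)$. At each image point choose a horoball disjoint from all $\SL_2(\Z)$-translates of $P$. If $R$ exceeds the distances from $\ell$ to these horoballs, then they all lie in $X$. The image points are then cusps of $X$, and $n(\cC) \geqslant n$. So $n(\cC) \to \infty$ as $R \to \infty$. \qed

\subsection{Proof of Theorem~\ref{th:mcg}}
Forgetting the punctures and acting on homology gives a surjection $\pi \colon \Mod(S_{g,n}) \to \Sp_{2g}(\Z)$. By the Birman exact sequence \cite{FM12}, its kernel is an extension of the Torelli group of the closed surface by a finitely generated surface braid group. For $g \geqslant 3$ the Torelli group is finitely generated by Johnson's theorem \cite{Joh83}, and hence so is $\ker\pi$.

Let $G \leqslant \Mod(S_{g,n})$ have finite index. By Theorem~\ref{th:main}, $N \cap \pi(G)$ is a finitely generated maximal subgroup of infinite index in $\pi(G)$. Its preimage in $G$ is maximal and has infinite index. This preimage is finitely generated, because $G \cap \ker\pi$ has finite index in $\ker\pi$. \qed

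\section{Open problems}\label{sec:open}

The subgroups in Theorem~\ref{th:mcg} contain a finite-index subgroup of $\ker\pi$, so the corresponding primitive actions have large kernels.

\begin{question}
Does $\Mod(S_{g,0})$, $g \geqslant 3$, have a faithful primitive action with finitely generated point stabilizers?
\end{question}

\begin{question}
Does $\Mod(S_{2,0})$ have a finitely generated maximal subgroup of infinite index?
\end{question}

\noindent Our argument does not apply in genus two, where the Torelli group is not finitely generated, as shown by McCullough and Miller \cite{MM86}.

\begin{question}
Does the analogue of Theorem~\ref{th:main} hold for cocompact lattices in $\Sp_{2g}(\R)$, $g \geqslant 3$?
\end{question}

\noindent Such lattices contain no transvections, so one would need a substitute for Corollary~\ref{cor:SV}.

\end{document}
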